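\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\M{\mathcal{M}}
\newcommand\K{\mathcal{K}}
\newcommand\wt{\widetilde}
\newcommand\AJ{\operatorname{AJ}}
\newcommand\Ab{\operatorname{Ab}}
\newcommand\St{\operatorname{St}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\Hess{\operatorname{Hess}}
\renewcommand\setminus{\smallsetminus}
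\newcommand\head[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\title[Branch curves of symplectic 4-manifolds]
{Branch curves of symplectic 4-manifolds: Abel-Jacobi map and stabilized fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the stabilized fundamental group of the branch curve complement for every braided covering of $\CP^2$ of degree $n\ge5$ with connected ramification curve. Up to a central subgroup, its reduced part is the kernel of an Abel-Jacobi (AJ) map. Moreover, the whole group has a presentation that involves only $n$, the group of the ramification curve, its peripheral subgroup and its meridian.

For the approximately holomorphic coverings of an integral symplectic 4-manifold, these data come from a torus bundle over the manifold. So the resulting invariants depend only on the oriented homotopy type, the symplectic class and the canonical class.

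Finally, we prove the conjecture of Auroux, Donaldson, Katzarkov and Yotov on the structure of these groups for all simply connected integral symplectic 4-manifolds, K\"ahler or not, and we determine the commutator subgroup exactly.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength\parindent{0pt}
\setlength\parskip{5pt}

%=========================================================
\section{Introduction}
%=========================================================
\subsection{Topology of branch curve complements}\

Every closed symplectic 4-manifold with integral symplectic class is a branched covering of $\CP^2$ \cite{A2,AK}. The branch curve and the monodromy determine the manifold, but they are too complicated to compare in practice. Following Zariski and Moishezon, one passes to the fundamental group of the complement of the curve.

\head{Stabilized groups}

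Let $(X,\omega)$ be a closed connected symplectic 4-manifold and $L$ a line bundle with $c_1(L)=[\omega]/2\pi$. For large $k$, three approximately holomorphic sections of $L^{\otimes k}$ define a covering $f_k\colon X\to\CP^2$, whose branch curve $D_k$ has cusps and nodes of both signs. Put
\[
L_k=k\,c_1(L),\qquad R_k=c_1(K_X)+3L_k,\qquad n=n_k=L_k^2=\deg f_k .
\]
The curve $D_k$ is canonical only up to creation and cancellation of pairs of nodes. Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY} therefore introduced the \emph{stabilized group} $G_k$. It is the quotient of $\pi_1(\CC^2\setminus D_k)$ in which two meridians commute whenever their monodromies are disjoint transpositions. The \emph{reduced subgroup} $G_k^0$ is the kernel of the map $G_k\to S_n\times\ZZ$ given by monodromy and linking number. For large $k$, both groups are invariants of $(X,\omega)$.

\head{The simply connected case}

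Let $\Lambda_k\subset\ZZ^2$ be the group of pairs $(\alpha\cdot L_k,\alpha\cdot R_k)$ for $\alpha\in H_2(X,\ZZ)$, and let $\mathcal R_n=\ker(\ZZ^n\xrightarrow{\sum}\ZZ)$. When $X$ is simply connected, \cite[Thm.~1.5]{ADKY} gives a surjection $\phi_k\colon\Ab G_k^0\to(\ZZ^2/\Lambda_k)\otimes\mathcal R_n$.

\begin{conjecture}[{\cite[Conj.~1.6]{ADKY}}]\label{conj}
If the symplectic manifold $X$ is simply connected and $k$ is large, then $\Ab G_k^0\cong(\ZZ^2/\Lambda_k)\otimes\mathcal R_n$ and $[G_k^0,G_k^0]$ is a quotient of $\ZZ_2^2$.
\end{conjecture}

The published evidence consists of calculations for particular projective surfaces. Moishezon \cite{Mo} treated $\CP^1\times\CP^1$, and later $\CP^2$. Robb \cite{R} treated linear projections of complete intersections. The Hirzebruch surface $\mathbb F_1$ and double covers of $\CP^1\times\CP^1$ are handled in \cite{ADKY}, whose \S4 surveys all these cases. The calculations start from an explicit degeneration of the surface, which a general symplectic manifold does not provide. Our main result is the following (Theorem~\ref{thm:main}).

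\begin{theorem}\label{thm:1}
Conjecture~\ref{conj} holds. More precisely, for $X$ simply connected and $k$ large,
\[
\Ab G_k^0\cong(\ZZ^2/\Lambda_k)\otimes\mathcal R_n,\qquad [G_k^0,G_k^0]\cong\ZZ_2^{\,\epsilon},
\]
where $\epsilon\in\{0,1,2\}$ counts how many of the equalities $w_2(X)=0$ and $w_2(X)=L_k\bmod 2$ hold. The commutator subgroup is central in $G_k$.
\end{theorem}

The rule for $\epsilon$ is the one that had been suggested by the known examples, cf.\ \cite{ADKY,A3}.

\head{Topological Abel-Jacobi maps}

We phrase our results with an AJ map, as in the work of Qiu \cite{Q}. He identifies the fundamental group of a moduli space of framed quadratic differentials with the kernel of the AJ map, which sends a surface braid to the sum of its strands in first homology. His proof has two halves: the kernel is generated by twists, and a few local relations among the twists suffice.

We prove an analogous statement in dimension four. Let $f\colon X\to\CP^2$ be any \emph{braided covering} (Definition~\ref{def:braided}), where $X$ need only be a smooth oriented 4-manifold. Let $G\supset G^0$ be its stabilized and reduced groups, $R$ the ramification curve, and $X^\circ=f^{-1}(\CC^2)$. Put
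\[
\Pi=\pi_1(X^\circ\setminus R),\qquad H=H_1(X^\circ\setminus R,\ZZ).
\]
A loop representing an element of $G^0$ lifts to $n$ loops in $X^\circ\setminus R$. This defines $\Phi\colon G^0\to\Pi^n$, and adding the $n$ loops defines $\AJ\colon\Pi^n\to H$. We show the following (Theorems~\ref{thm:ses} and~\ref{thm:ab}).

\begin{theorem}\label{thm:2}
For every braided covering there is an exact sequence
\begin{equation}\label{eq:ses}
1\to\K\to G^0\xrightarrow{\ \Phi\ }\Pi^n\xrightarrow{\ \AJ\ }H\to1
\end{equation}
with $\K$ central in $G$. If $H_1(R)\to H_1(X)$ is surjective, then $\Ab G^0\cong H\otimes\mathcal R_n$.
\end{theorem}

In particular, the first half of Conjecture~\ref{conj} needs no positivity at all.

\head{Arbitrary fundamental groups}

Let $z\in\Pi$ be a meridian of $R$ and $P\le\Pi$ the corresponding peripheral subgroup. In \S\ref{sec:pres} we define a group $\St_n(\Pi,P,z)$ by generators and relations. The next statement combines Theorems~\ref{thm:pres} and~\ref{thm:symp}.

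\begin{theorem}\label{thm:3}
For every braided covering, $G\cong\St_n(\Pi,P,z)$.

For the coverings $f_k$ of a symplectic manifold, with $k$ large, $P=\Pi=\pi_1(T_k)$. Here $T_k\to X$ is the fibre product of the circle bundles with Euler classes $L_k$ and $R_k$, and $z$ is the fibre of the second one.
\end{theorem}

So $G_k$ is determined by the oriented homotopy type of $X$ together with $c_1(L)$ and $c_1(K_X)$ (Corollary~\ref{cor:inv}). In \cite{ADKY} it was suspected that these groups cannot separate homeomorphic symplectic manifolds, and this confirms it whenever the two classes correspond.

Two limits should be stated. If $\pi_1(X)\ne1$, the presentation determines $\K$, but we give no closed formula for it. Also, we do not consider whether stabilization changes the group of a projective surface, which is the separate Conjecture~1.3 of \cite{ADKY}.

\subsection{Techniques}\

\head{The kernel of the AJ map (\S\ref{sec:AJ})}

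Meridians of the branch curve play the role of braid twists. As in \cite[\S2.4]{Q}, a third strand lets us write every commutator in terms of twists, and this gives exactness of \eqref{eq:ses} at $\Pi^n$.

Related kernels have appeared for projective surfaces. Shimada \cite{S} used the AJ kernel of a hyperplane section to study complements of Grassmannian dual varieties, with Conjecture~\ref{conj} in view. The closest earlier result is due to Liedtke \cite{L}, who builds on \cite{RTV}. He identifies a quotient of the fundamental group of the affine Galois closure with a central extension of $\ker(\pi_1(X^\circ)^n\to H_1(X^\circ))$. In that quotient the squares of all meridians are killed and braid relations are imposed on all adjacent pairs. Neither assumption is available in $G$.

\head{Local relations (\S\ref{sec:local})}

The main difficulty is to control $\ker\Phi$. Meridians that fix a given sheet act by conjugation on the meridians that move it. We glue these $n$ partial actions into one action of $G$. The gluing uses only commutation of disjoint meridians and the fact that $G$ is presented by conjugation relations. For groups with such presentations see Kulikov \cite{K} and Fenn-Rourke \cite{FR}. The use of a spare index is familiar from the proof that $K_2$ is central \cite[\S5]{Mi}.

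\head{Positivity and symbols (\S\ref{sec:symp})}

Symplectic geometry enters once, through Donaldson's Morse-theoretic proof of the Lefschetz theorem \cite{D,A1}, which we apply to the Jacobian of $f_k$. The commutator subgroup is then bounded above by a calculation modelled on Steinberg symbols \cite[\S9]{Mi}, and below by homomorphisms to $\Spin(n)$.

\subsection*{Convention}
\begin{itemize}
\item Paths are composed from right to left, so monodromy is a left action.
\item $[g,h]=ghg^{-1}h^{-1}$ and $\ZZ_2=\ZZ/2\ZZ$.
\item Homology has integer coefficients.
\end{itemize}

%=========================================================
\section{Topological Abel-Jacobi maps for branched coverings}\label{sec:AJ}
%=========================================================
\subsection{Braided coverings}\

\begin{definition}\label{def:braided}
Let $X$ be a closed connected oriented smooth 4-manifold. A smooth map $f\colon X\to\CP^2$ is a \emph{braided covering} if the following hold.
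\begin{itemize}
\item[(B1)] In oriented local charts, $f(u,v)$ is one of $(u,v)$, $(u^2,v)$, $(u^3-uv,v)$.
\item[(B2)] The image $D$ of the critical set $R$ has only cusps and transverse double points of either sign, and $R\to D$ is injective away from the double points.
\item[(B3)] $D$ misses the pole of a linear projection $\CP^2\dashrightarrow\CP^1$ and meets the fibres transversely and positively. The exceptions are finitely many fibres, each containing one node, cusp or simple tangency, as in \cite[\S2]{ADKY}.
\item[(B4)] $R$ is connected and $n=\deg f\ge5$.
\end{itemize}
\end{definition}

Fix a regular fibre $\ell_\infty$ of the projection, and put $\CC^2=\CP^2\setminus\ell_\infty$, $C=f^{-1}(\ell_\infty)$ and $X^\circ=X\setminus C$. Let $\ell\subset\CC^2$ be another regular fibre, with a base point $b$ far from $D$. The group $F=\pi_1(\ell\setminus D,b)$ is free on standard loops $\gamma_1,\dots,\gamma_d$. Write $\wt G=\pi_1(\CC^2\setminus D,b)$. We use three standard facts, all found in \cite[\S2]{ADKY}.
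\begin{itemize}
\item[(Z1)] $\wt G$ is the quotient of $F$ by the relations $\gamma_a=\beta_*\gamma_a$, where $\beta$ runs over the braid monodromy (Zariski-van Kampen).
\item[(Z2)] The meridian $(\gamma_1\cdots\gamma_d)^{-1}$ of $\ell_\infty$ is central in $\wt G$.
\item[(Z3)] The monodromy $\theta\colon\wt G\to S_n$ is surjective and sends each $\gamma_a$ to a transposition. The linking number $\deg\colon\wt G\to\ZZ$ sends each $\gamma_a$ to $1$.
\end{itemize}
The conjugates of the $\gamma_a$ are the \emph{geometric generators}. They form one conjugacy class, because $R$ is connected. Two of them are \emph{disjoint} if their transpositions are. The \emph{stabilized group} $G$ is the quotient of $\wt G$ by the commutators of all disjoint pairs, and $G^0=\ker(\theta,\deg)\le G$.

We use the following notation in $G$.
\begin{itemize}
\item $\M$ is the set of geometric generators, and $\M_{ij}=\M_{ji}$ is the nonempty subset lying over the transposition $(i\,j)$.
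\item $G[I]$ is the subgroup generated by the $\M_{ij}$ with $i,j\in I$, for $I\subset\{1,\dots,n\}$.
\item $G_i$ is the stabilizer of the sheet $i$, and $N_i=G[\{1,\dots,n\}\setminus\{i\}]$. The group $N_i$ is normal in $G_i$.
\end{itemize}
If $|I|\ge2$, then $(\theta,\deg)$ maps $G[I]$ onto the pairs $(\pi,m)$ with $\pi$ supported in $I$ and $\operatorname{sgn}\pi=(-1)^m$. Hence
\begin{equation}\label{eq:adjust}
g\,G[I]\cap G^0\ne\varnothing\quad\text{whenever $g$ fixes every sheet outside $I$.}
\end{equation}

\subsection{Tails}\

Let $D^\circ$ be the smooth part of $D\cap\CC^2$, and let $E\subset\CC^2\setminus D$ be the boundary circle bundle of a thin tubular neighbourhood of $D^\circ$. A \emph{tail} is a homotopy class of paths in $\CC^2\setminus D$ from $E$ to $b$, where the initial point may move in $E$. Since $E$ is connected, $\wt G$ acts transitively on tails, and the stabilizer of a tail is the image of $\pi_1(E)$ along it. The fibre of $E$ turns a tail $\lambda$ into a geometric generator $m(\lambda)$, with $m(g\lambda)=g\,m(\lambda)g^{-1}$.

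\begin{lemma}\label{lem:univ}
Let $\psi$ be a map from the set of tails to a group $\Gamma$. Suppose that
\[
\psi\big(m(\lambda)\lambda'\big)=\psi(\lambda)\psi(\lambda')\psi(\lambda)^{-1}
\]
for all $\lambda,\lambda'$, and that $\psi(\lambda),\psi(\lambda')$ commute when $m(\lambda),m(\lambda')$ are disjoint. Then $m(\lambda)\mapsto\psi(\lambda)$ defines a homomorphism $G\to\Gamma$.

In particular, every map $\psi\colon\M\to\Gamma$ with $\psi(yy'y^{-1})=\psi(y)\psi(y')\psi(y)^{-1}$ extends to a homomorphism $G\to\Gamma$.
\end{lemma}

\begin{proof}
Write $\gamma_a=m(\lambda_a)$ with $\lambda_a$ drawn in $\ell$, and define $\hat\psi\colon F\to\Gamma$ by $\gamma_a\mapsto\psi(\lambda_a)$. Induction on word length gives $\psi(w\lambda)=\hat\psi(w)\psi(\lambda)\hat\psi(w)^{-1}$ for $w\in F$.

A braid $\beta$ of the braid monodromy takes $\lambda_a$ to a path $w\lambda_{a'}$ in $\ell$, and then $\beta_*\gamma_a=w\gamma_{a'}w^{-1}$ in $F$. Transport $\lambda_a$ around the loop that gives $\beta$. Its initial point stays on $E$, and its endpoint traces a loop far from $D$, which is null-homotopic in $\CC^2\setminus D$. So $\lambda_a=w\lambda_{a'}$ as tails, and
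\[
\hat\psi(\beta_*\gamma_a)=\psi(w\lambda_{a'})=\psi(\lambda_a)=\hat\psi(\gamma_a).
\]
By (Z1), $\hat\psi$ descends to $\wt G$. It sends $m(\lambda)$ to $\psi(\lambda)$, because every tail has the form $w\lambda_a$. By the second hypothesis it descends to $G$.

For the last assertion take $\psi\circ m$. The second hypothesis holds because $yy'y^{-1}=y'$ in $G$ for disjoint $y,y'$.
\end{proof}

\subsection{The group of the ramification curve}\label{sec:Pi}\

Base $\Pi=\pi_1(X^\circ\setminus R)$ at the first point of $f^{-1}(b)$.

\begin{lemma}\label{lem:Pi}
Lifting loops to the first sheet induces an isomorphism $G_1/N_1\cong\Pi$.
\end{lemma}

\begin{proof}
The stabilizer $\wt G_1$ of the first sheet in $\wt G$ is $\pi_1(X^\circ\setminus f^{-1}D)$. Away from finitely many points, $f^{-1}D\setminus R$ is a smooth surface, and filling it in kills exactly its meridians. These are the lifts of the geometric generators that fix the first sheet. So $\Pi=\wt G_1/\wt N_1$, where $\wt N_1$ is generated by those geometric generators.

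If $y,y'$ are disjoint, one of them, say $y'$, fixes the first sheet. So does $yy'y^{-1}$, and hence $[y,y']\in\wt N_1$. Such commutators and their inverses generate the kernel of $\wt G\to G$.
\end{proof}

Let $S=G/N_1$. It has a left action of $G$ and a commuting free right action of $\Pi$. The $\Pi$-orbits are the \emph{sheets} $S_i=\{gN_1\mid\theta(g)1=i\}$. The stabilizer in $G$ of any point of $S_i$ is $N_i$.

Fix a tail $\lambda_0$ with $x=m(\lambda_0)\in\M_{12}$. The component $E'$ of $f^{-1}(E)$ that surrounds $R$ is a double cover of $E$. It is a circle bundle over the complement of finitely many points in $R$. Let $\wt P\le\wt G_1$ be the image of $\pi_1(E')$ along $\lambda_0$. The stabilizer of $\lambda_0$ is $\wt P\cup\wt Px$. It centralizes $x$, since the fibre is central in $\pi_1(E)$.

The \emph{peripheral subgroup} $P\le\Pi$ is the image of $\wt P$, and the \emph{meridian} $z\in P$ is the image of $x^2$. Thus $z$ is central in $P$. For $t_0=N_1\in S_1$ and $s_0=xt_0\in S_2$, we have
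\begin{equation}\label{eq:xact}
xt_0=s_0,\qquad xs_0=t_0z,\qquad ps_0=s_0\bar p,\qquad pt_0=t_0\bar p,
\end{equation}
where $p\in\wt P$ has image $\bar p\in P$. Also $x$ acts trivially on $S_i$ for $i\ge3$.

Let $\mu\in\Pi$ be the meridian of $C$. It is central by (Z2). It lies in $P$, because it is conjugate to a loop in $E'$ around a point of $R\cap C$.

\begin{lemma}\label{lem:H}
The surface $C$ is connected and $\pi_1(C)\to\pi_1(X)$ is surjective. There is an exact sequence
\[
H_2(X)\xrightarrow{\ \alpha\mapsto(\alpha\cdot C,\,\alpha\cdot R)\ }\ZZ^2\xrightarrow{\ (\mu,z)\ }H\to H_1(X)\to0 .
\]
If $H_1(R)\to H_1(X)$ is surjective, then so is $P\to H$.
\end{lemma}

\begin{proof}
Since $F\to\wt G$ is surjective, $f^{-1}(\ell\setminus D)$ is connected and its fundamental group surjects onto $\wt G_1$, hence onto $\pi_1(X)$. Its closure is isotopic to $C$, which proves the first claim. The sequence is that of the pair $(X,X^\circ\setminus R)$, whose second homology is $H^2(C\cup R)=\ZZ^2$ by duality. Finally, $P$ contains $\mu$ and $z$, and has the same image in $H_1(X)$ as $H_1(R)$.
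\end{proof}

\subsection{The kernel of the AJ map}\label{sec:ker}\

Choose a point $s_i\in S_i$ in each sheet. The \emph{entries} $\Phi_i(g)\in\Pi$ of $g\in G$ are defined by
\[
gs_i=s_{\theta(g)i}\,\Phi_i(g).
\]
On $G_i$, the map $\Phi_i$ is a surjective homomorphism with kernel $N_i$.

\begin{definition}
Put $\Phi=(\Phi_1,\dots,\Phi_n)\colon G^0\to\Pi^n$. The \emph{Abel-Jacobi map} is
\[
\AJ\colon\Pi^n\to H,\qquad(a_1,\dots,a_n)\mapsto\textstyle\sum_i[a_i].
\]
\end{definition}

\begin{remark}
Let $\Sigma=f^{-1}(\ell)$. A loop in $\ell\setminus D$ moves its $n$ preimages along a braid in the punctured surface $\Sigma\setminus R$. On such loops, $\sum_i[\Phi_i]$ is the AJ map of \cite[\S2.3]{Q} followed by $H_1(\Sigma\setminus R)\to H$.
\end{remark}

Let $A_{ij}\le G^0$ be the subgroup generated by the elements $y'y^{-1}$ with $y,y'\in\M_{ij}$. Its entries outside $\{i,j\}$ are trivial.

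\begin{lemma}\label{lem:gen}
The subgroups $A_{ij}$ generate $G^0$, and $\Phi_i(A_{ij})=\Pi$ for all $i\neq j$.
\end{lemma}

\begin{proof}
The $A_{ij}$ generate a normal subgroup of $G$. In the quotient, $\M_{ij}$ becomes a single element $t_{ij}$, and these elements conjugate one another as transpositions do. So the squares $t_{ij}^2$ are central. Being conjugate, they all equal one element $\zeta$. Modulo $\zeta$, the $t_{i,i+1}$ generate and satisfy the Coxeter relations of $S_n$. Hence the kernel of $\theta$ on the quotient is $\langle\zeta\rangle$. As $\deg\zeta=2$, the first claim follows.

We have $\Phi_i(G^0)=\Phi_i(G_i)=\Pi$ by \eqref{eq:adjust}. So the subgroups $\Phi_i(A_{ij})$, for $j\ne i$, generate $\Pi$. For distinct $i,j,k$, conjugation by an element of $\M_{jk}\subset N_i$ carries $A_{ij}$ to $A_{ik}$ and preserves the $i$-th entry. So these subgroups coincide.
\end{proof}

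\begin{theorem}\label{thm:image}
$\Phi(G^0)=\ker\AJ$.
\end{theorem}

\begin{proof}
The map $g\mapsto\sum_i[\Phi_i(g)]$ is a homomorphism $G\to H$. It is constant on the conjugacy class $\M$, so it vanishes in degree zero. Thus $\Phi(G^0)\subset\ker\AJ$.

Let $a,a'\in\Pi$ and let $i,j,k$ be distinct. Choose $g\in A_{ij}$ and $g'\in A_{ik}$ with $i$-th entries $a$ and $a'$. Then $[g,g']$ has $i$-th entry $[a,a']$, and its other entries are trivial. So $\Phi(G^0)$ contains $[\Pi,\Pi]^n$. Modulo this subgroup, $\Phi(A_{1j})$ consists of all vectors in $H^n$ with some $a$ in place $1$, with $-a$ in place $j$, and zero elsewhere. These generate the kernel of the sum $H^n\to H$.
\end{proof}

%=========================================================
\section{Local relations and the stabilized group}\label{sec:local}
%=========================================================
\subsection{Changing the auxiliary sheet}\

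The following proposition is the key step.

\begin{proposition}\label{pp:key}
For $j\ne k$, the subgroup $N_j\cap N_k$ centralizes $\M_{jk}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a coherent system of generators.} Choose any $y_i\in\M_{i,i+1}$ for $1\le i<n$. For $k<l$ put
\[
e_{kl}=(y_{k+1}\cdots y_{l-1})^{-1}\,y_k\,(y_{k+1}\cdots y_{l-1})\in\M_{kl}.
\]
Let $k<l<m$ and $v=y_{l+1}\cdots y_{m-1}$. Each factor of $v$ is disjoint from $e_{kl}$, and $e_{lm}=v^{-1}y_lv$. Therefore
\begin{equation}\label{eq:e}
e_{lm}^{-1}e_{kl}e_{lm}=v^{-1}y_l^{-1}e_{kl}\,y_lv=e_{km}.
\end{equation}

\emph{Step 2: a set to act on.} Fix $j$. For $k<l$, both different from $j$, define a bijection
\[
\varphi_{kl}\colon\M_{jk}\to\M_{jl},\qquad y\mapsto e_{kl}^{-1}ye_{kl}.
\]
Let $k<l<m$ be different from $j$, and $y\in\M_{jk}$. Since $e_{lm}$ commutes with $y$, equation \eqref{eq:e} gives
\[
\varphi_{lm}\varphi_{kl}(y)=e_{km}^{-1}e_{lm}^{-1}\,y\,e_{lm}e_{km}=\varphi_{km}(y).
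\]
So the $\varphi_{kl}$ identify all the sets $\M_{jk}$, for $k\ne j$, with one set $\Omega_j$. Put $\Omega=\bigsqcup_j\Omega_j$.

\emph{Step 3: partial actions.} For each $k$ define an action $\rho_k$ of $G_k$ on $\Omega$. It is trivial on $\Omega_k$, and it is conjugation on
\[
\bigsqcup_{j\ne k}\Omega_j=\bigsqcup_{j\ne k}\M_{jk}.
\]
We claim that $\rho_k(y)=\rho_l(y)$ whenever $y\in\M$ fixes the sheets $k<l$. Such a $y$ commutes with every element of $\M_{kl}$. In particular it commutes with $e_{kl}$, so the two permutations agree on $\Omega_j$ for $j\ne k,l$. On $\Omega_k$ and on $\Omega_l$, one of them is trivial by definition. The other is conjugation by $y$ on $\M_{kl}$, which is also trivial. This proves the claim.

\emph{Step 4: gluing.} For $y\in\M$ put $\rho(y)=\rho_k(y)$, where $k$ is any sheet fixed by $y$. As $n\ge5$, any $y,y'\in\M$ fix a common sheet $k$. Computing with $\rho_k$ gives $\rho(yy'y^{-1})=\rho(y)\rho(y')\rho(y)^{-1}$. By Lemma~\ref{lem:univ}, $\rho$ extends to an action of $G$. It agrees with $\rho_k$ on $N_k$ for every $k$.

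Now let $g\in N_j\cap N_k$. Then $\rho_j(g)=\rho(g)=\rho_k(g)$. On $\Omega_j=\M_{jk}$, the left side is trivial and the right side is conjugation by $g$.
\end{proof}

\subsection{The exact sequence and the abelianization}\

\begin{theorem}\label{thm:ses}
The subgroup $\bigcap_iN_i$ is central in $G$. In particular, \eqref{eq:ses} is exact with $\K=G^0\cap\bigcap_iN_i$ central.
\end{theorem}

\begin{proof}
By Proposition~\ref{pp:key}, the intersection centralizes $\M$, which generates $G$. Exactness follows from Theorem~\ref{thm:image}.
\end{proof}

\begin{theorem}\label{thm:ab}
If $H_1(R)\to H_1(X)$ is surjective, then $\Phi$ induces an isomorphism from $\Ab G^0$ onto $\ker(H^n\xrightarrow{\sum}H)=H\otimes\mathcal R_n$.
\end{theorem}

\begin{proof}
Write $A=\Ab G^0$ additively, and let $\varepsilon=(\varepsilon_i)\colon A\to H^n$ be induced by $\Phi$. It is equivariant for $G$, which permutes the factors of $H^n$ through $\theta$. Its image is $H\otimes\mathcal R_n$ by Theorem~\ref{thm:image}. All elements of $\M_{ij}$ act on $A$ by the same automorphism $t_{ij}$. For $g\in G^0$ and $y\in\M_{ij}$, the class of $[g,y]$ in $A$ is $(1-t_{ij})$ applied to the class of $g$.

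Consider the homomorphism $G^0\to A$ given by $g\mapsto[g,x]$. By Proposition~\ref{pp:key}, it factors through the surjection $(\Phi_1,\Phi_2)\colon G^0\to\Pi^2$, and hence through $H^2$. Let $p\in\wt P$. By \eqref{eq:adjust}, we may multiply it by an element of $G[\{3,\dots,n\}]$ to obtain an element of $G^0$. This element commutes with $x$, and by \eqref{eq:xact} its first two entries both have the class of $\bar p$ in $H$. Since $P\to H$ is surjective by Lemma~\ref{lem:H}, our homomorphism vanishes on the diagonal of $H^2$. By conjugation, we get homomorphisms $h_{ij}=-h_{ji}\colon H\to A$ with
\begin{equation}\label{eq:hij}
(1-t_{ij})\alpha=h_{ij}\big(\varepsilon_i(\alpha)-\varepsilon_j(\alpha)\big)\qquad(\alpha\in A).
\end{equation}
Applying $\varepsilon$ shows that $\varepsilon h_{ij}(a)$ has $a$ in place $i$, has $-a$ in place $j$, and is zero elsewhere.

The images of the $h_{ij}$ generate $A$. Indeed, let $y,y'\in\M_{ij}$ and write $y'=gyg^{-1}$. Replacing $g$ by $gy$ if necessary, we may assume that $g$ fixes $i$ and $j$. By \eqref{eq:adjust} we may then assume that $g\in G^0$. So $y'y^{-1}=[g,y]$, and Lemma~\ref{lem:gen} applies.

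Let $i,j,k$ be distinct. From $t_{jk}t_{ij}=t_{ik}t_{jk}$ and \eqref{eq:hij} we get $t_{jk}h_{ij}=h_{ik}$. Also \eqref{eq:hij} gives $(1-t_{jk})h_{ij}(a)=h_{jk}(-a)$. Hence $h_{jk}=h_{ik}-h_{ij}$. So $\sum_{j\ge2}h_{1j}\colon H^{n-1}\to A$ is surjective. Its composite with $\varepsilon$ is injective, and therefore $\varepsilon$ is injective.
\end{proof}

\subsection{A presentation by formal braid twists}\label{sec:pres}\

Identify $S$ with $\{1,\dots,n\}\times\Pi$ by means of the points $s_i$. For $s,t\in S$ in different sheets, let $\tau_{s,t}$ be the $\Pi$-equivariant permutation of $S$ that sends $t\mapsto s$ and $s\mapsto tz$, and fixes the other sheets pointwise.

\begin{definition}
The group $\St_n(\Pi,P,z)$ has a generator $\sigma(s,t)$ for each ordered pair $s,t\in S$ in different sheets. Its relations are
\begin{gather}
\sigma(sp,tp)=\sigma(s,t)=\sigma(tz,s)\qquad(p\in P),\label{eq:St1}\\
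\sigma(s,t)\,\sigma(s',t')\,\sigma(s,t)^{-1}=\sigma(\tau_{s,t}s',\tau_{s,t}t').\label{eq:St2}
\end{gather}
\end{definition}

\begin{theorem}\label{thm:pres}
There is an isomorphism $G\cong\St_n(\Pi,P,z)$ that sends $gxg^{-1}$ to $\sigma(gs_0,gt_0)$ for every $g\in G$.
\end{theorem}

\begin{proof}
By \eqref{eq:xact}, the element $gxg^{-1}$ acts on $S$ as $\tau_{gs_0,gt_0}$.

Put $\psi(g\lambda_0)=\sigma(gs_0,gt_0)$. This is well defined on tails: the stabilizer of $\lambda_0$ is $\wt P\cup\wt Px$, and \eqref{eq:xact} and \eqref{eq:St1} show that it does not change the symbol. Both hypotheses of Lemma~\ref{lem:univ} follow from \eqref{eq:St2}. So we get a homomorphism $G\to\St_n(\Pi,P,z)$ given by the stated formula.

We construct the inverse. By (Z3) and Theorem~\ref{thm:image}, every pair of points in different sheets has the form $(gs_0,gt_0)$. The element $g$ is unique up to right multiplication by $N_1\cap N_2$, which centralizes $x$ by Proposition~\ref{pp:key}. So $\sigma(gs_0,gt_0)\mapsto gxg^{-1}$ is well defined on generators. It respects \eqref{eq:St1}: by \eqref{eq:xact}, these relations amount to replacing $g$ by $gp$ with $p\in\wt P$, or by $gx$. It respects \eqref{eq:St2} by the first sentence of the proof. The two homomorphisms are inverse to each other on generators.
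\end{proof}

\begin{corollary}\label{cor:pres}
Suppose that $P=\Pi$. Then $z$ is central, and $G$ has generators $x_{ij}(a)$, for $i\ne j$ and $a\in\Pi$, with the defining relations $x_{ij}(a)=x_{ji}(a^{-1}z)$ and
\begin{equation}\label{eq:xrel}
\begin{aligned}
x_{ij}(a)\,x_{kl}(a')\,x_{ij}(a)^{-1}&=x_{kl}(a'),\\
x_{ij}(a)\,x_{jk}(a')\,x_{ij}(a)^{-1}&=x_{ik}(aa'),\\
x_{ij}(a)\,x_{ij}(a')\,x_{ij}(a)^{-1}&=x_{ij}(aa'^{-1}a),
\end{aligned}
\end{equation}
where $i,j,k,l$ are distinct. The element $x_{ij}(a)$ acts on $S$ by $s_j\mapsto s_ia$ and $s_i\mapsto s_ja^{-1}z$. For $g\in\ker\theta$,
\begin{equation}\label{eq:diag}
g\,x_{ij}(a)\,g^{-1}=x_{ij}\big(\Phi_i(g)\,a\,\Phi_j(g)^{-1}\big).
\end{equation}
\end{corollary}

\begin{proof}
Put $x_{ij}(a)=\sigma(s_ia,s_j)$. The first relation in \eqref{eq:St1} says that $\sigma(s_ia,s_ja')=x_{ij}(aa'^{-1})$, and the second that $x_{ij}(a)=x_{ji}(a^{-1}z)$. Using the latter, every case of \eqref{eq:St2} becomes one of the three in \eqref{eq:xrel}. Formula \eqref{eq:diag} is a case of $g\sigma(s,t)g^{-1}=\sigma(gs,gt)$.
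\end{proof}

%=========================================================
\section{On the stabilized groups of symplectic 4-manifolds}\label{sec:symp}
%=========================================================
\subsection{The Lefschetz property of the ramification curve}\

Let $(X,\omega)$ and $L$ be as in the introduction. Fix a compatible almost complex structure $J$ and a Hermitian connection on $L$ with curvature $-i\omega$. Norms are taken in the metric defined by $J$ and $\omega_k=k\omega$. We recall what we need from the construction of $f_k$.

\begin{theorem}[Auroux \cite{A2}, Auroux-Katzarkov \cite{AK}]\label{thm:AK}
For large $k$, the map $f_k$ satisfies \emph{(B1)--(B3)} and $f_k^*\mathcal O(1)\cong L^{\otimes k}$. Its ramification curve $R$ is cut out transversely by a section $\xi$ of $K_X\otimes L^{\otimes3k}$. For constants $c,\eta>0$ independent of $k$,
\begin{equation}\label{eq:AH}
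|\xi|,|\nabla\xi|\le c,\qquad|\bar\partial\xi|,|\nabla\bar\partial\xi|\le ck^{-1/2},\qquad
|\nabla\xi|\ge\eta\ \text{ wherever }|\xi|\le\eta .
\end{equation}
\end{theorem}

Here $\xi$ is the $(2,0)$-Jacobian of $f_k$, that is, $s\wedge\partial s\wedge\partial s$ for the triple $s$ of sections defining $f_k$. The bounds say that it is asymptotically holomorphic and uniformly transverse to zero; the latter is one of the genericity conditions in \cite{A2}. In that paper the Jacobian is taken for an almost complex structure that is $O(k^{-1/2})$-close to $J$ with all derivatives, which does not affect \eqref{eq:AH}.

The next proof is Donaldson's argument \cite{D}, cf.\ \cite{A1}. We include it because we need the conclusion for $X\setminus R$ rather than for $X$.

\begin{proposition}\label{pp:Lef}
Let $k$ be large and let $\nu$ be a closed tubular neighbourhood of $R$. Then $R$ is nonempty and connected, and $\pi_1(\partial\nu)\to\pi_1(X\setminus R)$ is surjective.
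\end{proposition}

\begin{proof}
On $X\setminus R$ put $u=\log|\xi|^2$, $\alpha=\nabla\xi/\xi$ and $\beta=\bar\partial\xi/\xi$. Then $du=2\operatorname{Re}\alpha$. The form $d\alpha$ is the curvature of $K_X\otimes L^{\otimes3k}$, so $d\alpha=-3i\omega_k+O(k^{-1})$.

At a critical point of $u$, the form $\alpha$ is imaginary, so $|\partial\xi|=|\bar\partial\xi|=O(k^{-1/2})$. For large $k$, \eqref{eq:AH} then forces $|\xi|>\eta$ there, and hence $d\beta=O(k^{-1/2})$. From $\alpha\circ J=i\alpha-2i\beta$ we get
\[
d(du\circ J)=-2\operatorname{Im}d\alpha+4\operatorname{Im}d\beta=6\omega_k+O(k^{-1/2})
\]
at that point. Thus, for every unit tangent vector $v$ there,
\[
\Hess u(v,v)+\Hess u(Jv,Jv)=-d(du\circ J)(v,Jv)<0 .
\]
So the Hessian is not positive semidefinite on any complex line. A real subspace of dimension three contains a complex line, so the Hessian has at least two negative eigenvalues. In particular $u$ has no local minimum, and $R\ne\varnothing$.

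The critical set of $u$ is compact. A small perturbation near it makes $u$ a Morse function with all indices at least two. This function is proper and bounded above, and a low sublevel set is a punctured tubular neighbourhood of $R$. So, up to homotopy, the connected space $X\setminus R$ is obtained from $\partial\nu$ by attaching cells of dimension at least two. The proposition follows.
\end{proof}

Since $n_k\to\infty$, the map $f_k$ is therefore a braided covering for large $k$. The classes of $C$ and $R$ are $L_k$ and $R_k$.

\subsection{Torus bundles}\

\begin{theorem}\label{thm:symp}
For large $k$, we have $P=\Pi\cong\pi_1(T_k)$, with $\mu$ and $z$ corresponding to the two circle fibres. Hence $G_k$ has the presentation of Corollary~\ref{cor:pres}.
\end{theorem}

\begin{proof}
Up to isotopy in $X\setminus R$, the bundle $E'$ is the restriction of $\partial\nu$ to the complement of finitely many points of $R$. So $P$ surjects onto $\pi_1(X\setminus R)$ by Proposition~\ref{pp:Lef}. The kernel of $\Pi\to\pi_1(X\setminus R)$ is generated by the central element $\mu\in P$. Hence $P=\Pi$.

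It follows that $z$ is central too. So the kernel of $\Pi\to\pi_1(X)$ is the abelian group $\langle\mu,z\rangle$. Let $\wt X$ be the universal cover of $X$, and let $\wt C,\wt R$ be the preimages of $C,R$. They are connected, by Lemma~\ref{lem:H} and Proposition~\ref{pp:Lef}. The kernel, being abelian, equals $H_1(\wt X\setminus(\wt C\cup\wt R))$. By duality, this is the cokernel of
\[
\pi_2(X)=H_2(\wt X)\to H^2_c(\wt C\cup\wt R)=\ZZ^2,\qquad\alpha\mapsto(\alpha\cdot L_k,\alpha\cdot R_k).
\]
By the homotopy sequence of $T_k\to X$, the same cokernel is the kernel of $\pi_1(T_k)\to\pi_1(X)$.

Normalize sections that cut out $C$ and $R$ transversely. This gives a map $X^\circ\setminus R\to T_k$ over $X$, which sends $\mu$ and $z$ to the two fibres. It induces an isomorphism on the two kernels, and hence on fundamental groups.
\end{proof}

\begin{corollary}\label{cor:inv}
Let $k$ be large.
\begin{enumerate}
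\item If an orientation-preserving homotopy equivalence between two integral symplectic 4-manifolds matches their classes $c_1(L)$ and $c_1(K_X)$, then their groups $G_k$ are isomorphic, compatibly with $\theta$ and the geometric generators.
\item $G_k$ is virtually solvable (resp.\ virtually nilpotent) if and only if $\pi_1(X)$ is.
\end{enumerate}
\end{corollary}

\begin{proof}
The homotopy equivalence matches $n$ and $(\pi_1(T_k),z)$, which gives (1). For (2), the finite index subgroup $\ker\theta$ surjects onto $\Pi$. By Theorem~\ref{thm:ses}, it is a central extension of a subgroup of $\Pi^n$. Finally, $\Pi$ is a central extension of $\pi_1(X)$.
\end{proof}

Part (2) is the stabilized symplectic counterpart of Teicher's virtual solvability conjecture \cite{T}. For projective surfaces, the necessity of the condition on $\pi_1(X)$ was observed in \cite{L}.

\subsection{Symbols and spin lifts}\

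\begin{proposition}\label{pp:K}
Let $f$ be a braided covering such that $X$ is simply connected and $\Pi$ is abelian. Then $[G^0,G^0]=\K$. If $z$ is a square in $\Pi$, this group is trivial. Otherwise it is isomorphic to $\Pi\otimes\ZZ_2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:H}, $\Pi=H$ is generated by $\mu$ and $z$. So $P=\Pi$ and Corollary~\ref{cor:pres} applies. Theorem~\ref{thm:ab} gives $[G^0,G^0]=\K$.

\emph{The symbol.} Put $h_{ij}(a)=x_{ij}(a)x_{ij}(1)^{-1}$. Its entries are $a$ in place $i$ and $a^{-1}$ in place $j$, and these elements generate $G^0$ by Lemma~\ref{lem:gen}. For $g,g'\in\ker\theta$, the commutator $[g,g']$ lies in the central subgroup $\K$. So it is bimultiplicative, and by Theorem~\ref{thm:ses} it depends only on the entries of $g$ and $g'$. By \eqref{eq:diag}, $[g,h_{ij}(a)]$ depends on $g$ only through $\Phi_i(g)\Phi_j(g)^{-1}$. Conjugation in $G$ permutes entries and fixes $\K$. Hence there is a single bimultiplicative map $c\colon\Pi\times\Pi\to\K$ with
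\[
[g,h_{ij}(a)]=c\big(\Phi_i(g)\Phi_j(g)^{-1},a\big)\qquad\text{for all }i\ne j,
\]
and its values generate $\K$.

\emph{The upper bound.} Let $y=x_{12}(1)$, $h=h_{12}(a)$ and $g=h_{13}(a)$. By \eqref{eq:diag} and \eqref{eq:xrel},
\[
gyg^{-1}=x_{12}(a)=hy,\qquad y(hy)y^{-1}=x_{12}(a^{-1})=g^{-1}yg .
\]
The second equation gives $yhy^{-1}=g^{-1}ygy^{-1}$, and by the first this equals $g^{-1}h^{-1}g$. Therefore
\[
(hy)^2=h\,(g^{-1}h^{-1}g)\,y^2=c(a,a)\,y^2 .
\]
On the other hand, $y^2$ has entries $(z,z,1,\dots,1)$, so $(hy)^2=gy^2g^{-1}=c(z,a)^{-1}y^2$. Thus
\begin{equation}\label{eq:symbol}
c(a,a)\,c(z,a)=1\qquad(a\in\Pi).
\end{equation}
Applying \eqref{eq:symbol} to a product gives $c(a,a')c(a',a)=1$. So $c(a,a)^2=1$ and $c(a,a)=c(z,a)$. Hence the values of $c$ on pairs from $\{\mu,z\}$ lie in the image of the homomorphism
\[
\kappa\colon\Pi\to\K,\qquad\kappa(a)=c(z,a).
\]
So $\kappa$ is surjective, and every element of $\K$ has square $1$. If $z=w^2$, then $\kappa(a)=c(w,a)^2=1$, and $\K$ is trivial.

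\emph{The lower bound.} Suppose that $z$ is not a square. Let $\chi\colon\Pi\to\{\pm1\}$ be a character with $\chi(z)=-1$. Let $G$ act on $\RR^n$, with orthonormal basis $v_1,\dots,v_n$, by
\[
gv_i=\chi(\Phi_i(g))\,v_{\theta(g)i}.
\]
Then $x_{ij}(a)$ acts as a quarter turn in the plane of $v_i$ and $v_j$. A quarter turn has a preferred lift to $\Spin(n)$, obtained by lifting the shortest path of rotations from the identity. This choice is equivariant under conjugation. By Lemma~\ref{lem:univ}, the action lifts to a homomorphism $G\to\Spin(n)$.

In the Clifford algebra, $h_{13}(z)$ maps to $\pm v_1v_3$. The element $h_{12}(a)$ maps to $\pm1$ if $\chi(a)=1$, and to $\pm v_1v_2$ otherwise. As $v_1v_3$ and $v_1v_2$ anticommute, $\kappa(a)=[h_{13}(z),h_{12}(a)]$ maps to $\chi(a)$.

So $\ker\kappa$ lies in the kernel of every such $\chi$. These characters form the complement of a hyperplane in the dual of $\Pi\otimes\ZZ_2$, so they span it. Hence $\ker\kappa$ is exactly the subgroup of squares.
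\end{proof}

\subsection{The main theorem}\

\begin{theorem}\label{thm:main}
Let $X$ be simply connected and $k$ large. Then $\Ab G_k^0\cong(\ZZ^2/\Lambda_k)\otimes\mathcal R_n$, and $\phi_k$ is an isomorphism. The group $[G_k^0,G_k^0]$ is central in $G_k$ and isomorphic to $\ZZ_2^{\,\epsilon}$, with $\epsilon$ as in Theorem~\ref{thm:1}.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:symp}, $\Pi=H=\ZZ^2/\Lambda_k$, with $\mu=(1,0)$ and $z=(0,1)$. Theorem~\ref{thm:ab} gives the abelianization. The map $\phi_k$ is then a surjection between isomorphic finitely generated abelian groups, so it is an isomorphism.

A character of $\Pi$ with values in $\ZZ_2$ is a pair $(p,q)\in\ZZ_2^2$ with $pL_k+qR_k=0$ in $H^2(X,\ZZ_2)$. It is nontrivial on $z$ exactly when $q=1$. We have $R_k=w_2(X)+L_k$ modulo $2$. So $(1,1)$ is a character if and only if $w_2(X)=0$, and $(0,1)$ is one if and only if $w_2(X)=L_k\bmod2$. Thus exactly $\epsilon$ characters are nontrivial on $z$.

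If $\epsilon=0$, then $z$ is a square. Otherwise $\epsilon=2^{r-1}$, where $r\in\{1,2\}$ is the dimension of $\Pi\otimes\ZZ_2$, and so $\epsilon=r$. Proposition~\ref{pp:K} completes the proof.
\end{proof}

\appendix
%=========================================================
\section{Examples}
%=========================================================
\subsection{Rational surfaces}\

The formulae of Theorem~\ref{thm:main} give the table below. In the last row, $\mathsf f$ and $\mathsf e$ are the fibre and the exceptional section. All three rows agree with the braid monodromy calculations in \cite[Thms.~4.1, 4.2, 4.5]{ADKY}.

\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{llll}
$X$ & $L_k$ & $\ZZ^2/\Lambda_k$ & $\epsilon$\\ \hline
$\CP^2$ & $\mathcal O(k)$ & $\ZZ\oplus\ZZ_{\gcd(k,3)}$ & $1$ if $k$ is odd, else $0$\\
$\CP^1\times\CP^1$ & $\mathcal O(p,q)$ & $\ZZ^2/\langle(p,2),(q,2)\rangle$ & $2$ if $p,q$ are even, else $1$\\
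$\mathbb F_1$ & $p\mathsf f+q\mathsf e$ & $\ZZ/(3q-2p)$ & $1$ if $p$ is odd and $q$ even, else $0$
\end{tabular}
\end{center}

\subsection{Knot surgery}\

Let $X$ be obtained from an elliptic K3 surface by surgery on a fibred knot of genus $h$ \cite{FS}. It is simply connected and spin, and it carries symplectic forms with canonical class $2h\mathsf f$, where $\mathsf f$ is the class of the elliptic fibre. For an integral such form and large $k$,
\[
\ZZ^2/\Lambda_k\cong\ZZ^2\big/\{(\alpha\cdot L_k,\ 2h\,\alpha\cdot\mathsf f)\mid\alpha\in H_2(X)\}.
\]
The commutator subgroup of $G_k^0$ is $\ZZ_2^2$ if $L_k$ is divisible by two, and $\ZZ_2$ otherwise. Once the classes $L_k$ and $\mathsf f$ are fixed, $G_k$ depends on the knot only through $h$. The smooth type of $X$, in contrast, remembers the whole Alexander polynomial.

\end{document}
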